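\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\title{Hecke operators and the growth of regulators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{subsection}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\begin{abstract}
Can a primitive integral Hecke eigenclass be exponentially large in the volume? For weight two eigenforms of bounded degree on definite quaternion algebras over $\Q$, we show that it cannot. This gives sublinear bounds for heights of modular abelian varieties. We also prove the regulator conjecture of Bergeron and Venkatesh for hyperbolic $3$-manifolds with bounded first Betti number and a growing number of Hecke operators of bounded degree.
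\end{abstract}
\maketitle
\tableofcontents

\section{Subexponential regulators}

Let $M$ be a closed hyperbolic $3$-manifold of volume $V$. Give $H^1(M,\R)$ the $L^2$ metric on harmonic forms, and define the \emph{regulator}
$$R(M)=\vol\big(H^1(M,\R)/H^1(M,\Z)\big)^2 .$$
The Cheeger--M\"uller theorem computes $|H_1(M,\Z)_{\tors}|\cdot R(M)/V$ from the spectrum of $M$. To learn about torsion from this, one has to bound $R(M)$. When the injectivity radius is bounded below, linear algebra gives $\log R(M)\ll V$. This cannot be improved in general \cite{BD}, and it is as large as the torsion one hopes to detect.

\subsection{}
Bergeron and Venkatesh conjectured that $\log R(M)=o(V)$ for congruence manifolds whose injectivity radius tends to infinity \cite[Conjecture 9.2]{BV}. They singled out $b_1(M)=1$ as a case which already contains the difficulty, and suggested that Hecke operators should help. Bergeron, \c{S}eng\"un and Venkatesh \cite{BSV} later proved polynomial bounds for base change classes. Assuming the Szpiro conjecture and a form of the Birch--Swinnerton-Dyer conjecture, they also treated certain classes attached to elliptic curves. Both arguments depend on knowing where the class comes from.

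Here we obtain unconditional bounds from the Hecke relations alone.

\subsection{}
Let $F$ be a number field with one complex place and $\mathsf B$ a quaternion division algebra over $F$, ramified at all real places. Let $\G$ be $\mathrm{SL}_1(\mathsf B)$ or $\mathrm{PGL}_1(\mathsf B)$. A \emph{congruence manifold} is $M=\Gamma\backslash\HH^3$, where $\Gamma$ is the image of $\G(F)\cap K$ in $\mathrm{PGL}_2(\C)$, assumed torsion-free, and $K\subset \G(\mathbb A_{F,f})$ is compact open. A prime $\mathfrak q$ of $F$ is \emph{good} for $M$ if $\mathsf B$ splits at $\mathfrak q$ and $K=K_{\mathfrak q}K^{\mathfrak q}$ with $K_{\mathfrak q}$ hyperspecial.

\begin{thm}\label{hyp}
Given $\varepsilon>0$ and $b,P\geq 1$, there exist $s$ and $\rho$ with the following property. If a congruence manifold $M$ has $b_1(M)\le b$, injectivity radius at least $\rho$, and at least $s$ good primes of norm at most $P$, then
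$$|\log R(M)|\le \varepsilon\, \vol(M).$$
\end{thm}

Thus the regulator conjecture holds along every sequence for which $b_1$ is bounded and the number of good primes of norm at most some fixed $P$ tends to infinity. Along such a sequence, homological torsion and analytic torsion have the same exponential growth. Fields with one complex place in which $2$ splits completely exist in every degree $\geq 2$, so the condition on primes can be met.

\subsection{}
For definite quaternion algebras we need no such condition. Let $N=N^-N^+$, where the factors are coprime and $N^-$ is a product of an odd number of distinct primes. Let $X$ be the set of right ideal classes of an Eichler order of level $N^+$ in the quaternion algebra over $\Q$ of discriminant $N^-$. It is a locally symmetric space of dimension zero, and $|X|$ is $N/12$ up to a factor $O(\log\log N)$.

Let $\TT$ be the polynomial ring over $\Z$ in the Hecke operators $T_p$ ($p\nmid N$, $p\le N^4$) and the Atkin--Lehner involutions $W_q$ ($q\mid N$). It acts on functions on $X$, and by transposition on $\Z[X]$. A \emph{system of eigenvalues of degree $d$} is a homomorphism $\lambda$ from $\TT$ to the integers of a totally real field of degree $d$, such that $\lambda(W_q)=\pm1$ and every conjugate of $\lambda(T_p)$ has absolute value at most $p+1$. It need not come from a modular form. With $I=\ker\lambda$, put
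$$L_\lambda=\{u\in\Z^X: Iu=0\},\qquad H_\lambda=\Z[X]/I\,\Z[X],$$
and let $\vol(L_\lambda)\geq 1$ be the covolume of $L_\lambda$ in its span inside Euclidean space $\R^X$.

\begin{thm}\label{def}
For $N\geq 16$ and every system of eigenvalues $\lambda$ of degree $d$,
$$\log\vol(L_\lambda)+\log|(H_\lambda)_{\tors}|\ \ll_d\ \frac{N}{(\log\log N)^{1/3}} .$$
\end{thm}

\noindent\emph{Remark.} One Hecke operator is not enough. For $N\equiv 1 \bmod 12$ prime, the torsion in the cokernel of $T_2-3$ counts the spanning trees of a cubic graph, and grows exponentially \cite{McK}. The contrast resembles the one predicted in \cite{BV} between deficiency $\delta=1$ and $\delta\geq2$.

\medskip

Let $f$ be a newform of weight two on $\Gamma_0(N)$ and $A_f$ the corresponding optimal quotient of $J_0(N)$. The \emph{modular degree} $m_f$ is the square root of the degree of $A_f^\vee\to J_0(N)\to A_f$. We write $h(A_f)$ for the Faltings height over $\Q$.

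\begin{cor}\label{height}
Suppose that some prime divides $N\geq16$ exactly once, and let $d=\dim A_f$. Then
$$\max\big(\log m_f,\ h(A_f)\big)\ \ll_d\ \frac{N}{(\log\log N)^{1/3}} .$$
\end{cor}

For elliptic curves, Murty and Pasten \cite{MP} proved a bound $O(N\log N)$. Pasten \cite{Pa} recently bounded the logarithm of the discriminant by $O(N\log\log N)$, and by $O(N)$ for semistable curves. In higher dimension von K\"anel \cite{vK} bounded the height by a power of the conductor.

\subsection{}
These results fall short of the main conjectures of \cite{BV}. We prove nothing about small eigenvalues of the Laplacian, so we do not obtain torsion growth with trivial coefficients. Nor do we prove the regulator conjecture over a fixed field: there Theorem \ref{hyp} gives only a fixed $\varepsilon$. We also do not know how to verify that $b_1$ is bounded and nonzero along a given sequence.

\subsection{}
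The idea is to read the covolume of a lattice as the number of well separated points on the corresponding torus. Such points are Hecke eigenfunctions with values in $\R/\Z$. On a product of stars in the trees at several primes, an eigenfunction is determined by a proportion $\prod\frac{p+1}{p+2}$ of its values, and this tends to zero. Over $\Q$, with all primes up to $Y$, the saving of $\log Y$ is cancelled by the loss of $\log Y$ digits of precision. Lemma \ref{labels} supplies a second saving: a star with $p+2$ vertices can be almost entirely recovered from $p+3$ disjoint families of stars.

Several tools are borrowed. The count of free values is familiar from Kubert's distributions \cite{Ku}. Bounding entropy by a covering goes back to Shearer \cite{CGFS}, and Lemma \ref{area} is a form of the area theorem of coding theory (see \cite{KK}). Sparse random configurations were used to bound homology in higher rank by Fr\k{a}czyk--Mellick--Wilkens \cite{FMW} and Slutsky \cite{Sl}. Lemma \ref{ampl} is a standard amplification, and the passage from modular degree to height is due to Frey in dimension one.

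\subsection{Organization of the paper.}
Theorem \ref{hyp} needs only the first saving, and is proved in \S\ref{s:hyp}. The main counting estimate is in \S\ref{s:ent}. We deduce Theorem \ref{def} in \S\ref{s:def} and Corollary \ref{height} in \S\ref{s:ht}. We end with two questions in \S\ref{s:q}.

\section{Hyperbolic $3$-manifolds}\label{s:hyp}

Let $M$ be as in Theorem \ref{hyp}, with $\rho\geq 10$. We may assume $b_1=b_1(M)\geq1$. Fix a set $S$ of $s$ good primes of norm at most $P$, and put $D=(2P^2+2P)^b$.

\subsection{Boxes.}\label{boxes}
For $\mathfrak q\in S$, let $\mathcal V_{\mathfrak q}$ be the set of vertices of the Bruhat--Tits tree at even distance from the vertex fixed by $K_{\mathfrak q}$. Put $\mathcal V=\prod_S\mathcal V_{\mathfrak q}$, with base point $c$. Let $\Gamma_S\subset \mathsf B^\times/F^\times$ be the image of the elements of $\G(F)$ which lie in $K$ away from $S$ and preserve each $\mathcal V_{\mathfrak q}$. By strong approximation $\Gamma_S$ is transitive on $\mathcal V$, and the stabilizer of $c$ is $\Gamma$. So there is a projection
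$$\varpi:\HH^3\times\mathcal V\longrightarrow\Gamma_S\backslash(\HH^3\times\mathcal V)=M.$$

Let $T_{\mathfrak q}$ be the sum over the vertices at distance $2$ in the $\mathfrak q$-coordinate. It acts on harmonic $1$-forms on $M$ and preserves $H^1(M,\Z)$. Its characteristic polynomial $\chi_{\mathfrak q}$ is monic and integral of degree $b_1$, with roots bounded by $P^2+P$. For $\omega$ harmonic and $z,z'\in\HH^3$, the function
\begin{equation}\label{seg}
u(v)=\int_{[z,z']\times\{v\}}\varpi^*\omega\qquad(v\in\mathcal V)
\end{equation}
satisfies $\chi_{\mathfrak q}(T_{\mathfrak q})u=0$.

Let $B_{\mathfrak q}(v)\subset \mathcal V_{\mathfrak q}$ be the ball of radius $2b_1$ about $v_{\mathfrak q}$; it has at most $D$ elements. Put $B(v)=\prod_S B_{\mathfrak q}(v)$ and $\beta=|B(v)|\le D^s$. The equation $\chi_{\mathfrak q}(T_{\mathfrak q})u(v)=0$ is an integral relation among the values of $u$ on $B_{\mathfrak q}(v)$. Its $\ell^1$ norm is at most $D$, and the outermost vertices have coefficient $1$.

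Call \emph{$k$-box} a subset of $\mathcal V$ which is a product of $k$ such balls and $s-k$ points. Eliminating one outermost vertex in each of the $k$ directions, we find:
\begin{quote}
$(*)$ \ A $k$-box has a subset of proportion at most $(1-1/D)^k$ such that every value of $u$ on the box is a fixed integral combination, of $\ell^1$ norm at most $D^k$, of its values on the subset.
\end{quote}

Call $\varpi(z,v)\in M$ \emph{regular} if the $\beta$ points $\varpi(z,v')$, $v'\in B(v)$, are at mutual distance greater than $2$.

\begin{lem}\label{sep}
The irregular points have volume at most $\eta V$, where $\eta=\beta^2e^{2-\rho}$.
\end{lem}

\begin{proof}
We work on the finite cover $\Gamma'\backslash\HH^3$, where $\Gamma'\subset\Gamma$ is the pointwise stabilizer of $B(c)$. Fix $v\neq v'$ in $B(c)$. For $\gamma\in\Gamma_S$ with $\gamma v'=v$, put $C_\gamma(r)=\{z:\dist(z,\gamma z)\le r\}$. The points $\varpi(z,v)$ and $\varpi(z,v')$ are within distance $2$ exactly when $z$ lies in some $C_\gamma(2)$.

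Let $2<r<\rho$. The sets $C_\gamma(r)$ are disjoint: a point $z$ common to $C_\gamma(r)$ and $C_{\gamma'}(r)$ would give a nontrivial element $\gamma'\gamma^{-1}$ of the stabilizer of $v$ moving $\gamma z$ by less than $2\rho$. They are permuted by $\Gamma'$.

Each $\gamma$ is nontrivial, and is not parabolic because $\mathsf B$ is a division algebra. So $C_\gamma(2)$ is empty or a tube of some radius $a$ about the axis of $\gamma$. In the second case $C_\gamma(r)$ contains the tube of radius $a+(r-2)/2$. The volume of a tube per unit length is proportional to $\sinh^2$ of its radius, and $\sinh^2(a+x)\geq e^{2x}\sinh^2a$. Hence the $C_\gamma(2)$ fill a proportion at most $e^{2-r}$ of $\Gamma'\backslash\HH^3$. Let $r\to\rho$ and sum over $v,v'$.
\end{proof}

\subsection{A random net.}
Fix $t\geq1$ and an integer $1\le k\le s$. Taking $\rho$ large, we may assume $V\geq\beta$. Choose $m=\lceil tV/\beta\rceil$ independent uniform points $x_i=\varpi(z_i,c)$ of $M$. The \emph{sites} of $x_i$ are the points $\varpi(z_i,v)$ with $v\in B(c)$. Let $Z$ be the set of sites of the regular $x_i$, and $U$ the set of points at distance at least $1/4$ from $Z$.

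Let $\nu$ be the volume of a ball of radius $1/4$. A point $y=\varpi(z,v)$ is within $1/4$ of a site of $x_i$ exactly when $x_i$ is within $1/4$ of some $\varpi(z,v')$, $v'\in B(v)$. For regular $y$ this has probability $\beta\nu/V$. Allowing for irregular $y$ and irregular $x_i$, we get
$$\EE\,\vol(U)\ll (e^{-t\nu}+t\eta)V.$$

Let $Z_1$ be a maximal $1/4$-separated subset of $Z$. Let $Z_2$ be a maximal $1/2$-separated set of points at distance at least $1/2$ from $Z$; then $|Z_2|\le\vol(U)/\nu$. The set $Z_1\cup Z_2$ is $1/4$-separated and $3/4$-dense. The open unit balls about its points form a good cover of $M$, whose nerve has bounded valence. We regard the edges of the nerve as geodesic segments of length less than $2$.

An edge with both ends in $Z_1$ joins sites of $x_i$ and $x_j$ with $i\ne j$. So it is the image of $[z_i,\gamma z_j]\times\{v\}$ for a quadruple
\begin{equation}\label{quad}
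(i,j,\gamma,v),\qquad i\neq j,\quad \gamma\in\Gamma_S,\quad \dist(z_i,\gamma z_j)<2,\quad v\in B(c)\cap B(\gamma c).
\end{equation}
Call the quadruple \emph{rich} if $c$ and $\gamma c$ have at least $k$ equal coordinates, and \emph{poor} otherwise. For a fixed rich $(i,j,\gamma)$, the set $B(c)\cap B(\gamma c)$ is a disjoint union of $k$-boxes.

Fix $i\neq j$, $v\in B(c)$ and $c'\in B(v)$. The expected number of $\gamma$ with $\gamma c=c'$ and $\dist(z_i,\gamma z_j)<2$ is the volume of a ball of radius $2$, divided by $V$. So the expected number of quadruples is $O(m^2\beta^2/V)=O(t^2V)$. As $c'$ runs uniformly over $B(v)$, the events $c'_{\mathfrak q}=c_{\mathfrak q}$ are independent, each of probability at least $1/D$. So the expected number of poor quadruples is $O(t^2\xi V)$, where $\xi$ is the probability of fewer than $k$ successes in $s$ independent trials of probability $1/D$.

\begin{lem}\label{classes}
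Given $\varepsilon'>0$, one can choose $t,k,s,\rho$ in terms of $\varepsilon',b,P$ so that the following holds for some net. The harmonic $1$-forms on $M$ fall into at most $e^{\varepsilon'V}$ classes, and if $\omega,\omega'$ are in the same class then $\int_e(\omega-\omega')$ is within $1/4$ of an integer for every edge $e$.
\end{lem}

\begin{proof}
Cut $\R/\Z$ into $4D^k$ equal arcs. For each $k$-box of rich quadruples, record the arc containing the integral \eqref{seg} at each point of the subset given by $(*)$. For each poor quadruple, and each edge meeting $Z_2$, record the quarter of $\R/\Z$ containing the integral. Two forms with the same record have the required property. The logarithm of the number of possible records has expectation
$$\ll V\Big(t^2(1-1/D)^k\log(4D^k)+t^2\xi+e^{-t\nu}+t\eta\Big).$$
This is at most $\varepsilon'V$ if we take $t$, then $k$, then $s$, then $\rho$ large enough.
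\end{proof}

\subsection{Proof of Theorem \ref{hyp}.}
Let $\omega,\omega'$ be in the same class. The cocycle $e\mapsto\int_e(\omega-\omega')$ on the nerve represents the class of $\omega-\omega'$. Since $3/4<1$, the nearest integers again form a cocycle. So $\omega-\omega'$ differs from an integral class by the class of a cocycle bounded by $1/4$. A partition of unity with bounded gradients turns the latter into a closed form of sup norm $O(1)$. Its harmonic representative then has $L^2$ norm $O(\sqrt V)$.

The torus $H^1(M,\R)/H^1(M,\Z)$ is therefore covered by $e^{\varepsilon'V}$ balls of radius $O(\sqrt V)$, and
$$\log R(M)\le 2\varepsilon'V+O(b\log V).$$

In the other direction, $\pi_1(M)$ is generated by loops of length $O(V)$, and the sup norm of a harmonic form is bounded by a constant times its $L^2$ norm. So a nonzero integral class has norm $\gg1/V$, and Minkowski's theorem gives $\log R(M)\geq-O_b(\log V)$. As $V\to\infty$ with $\rho$, the theorem follows. \qed

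\section{Eigenfunctions modulo one on a product of trees}\label{s:ent}

\subsection{Notation.}\label{notation}
Now $S$ is a finite set of rational primes. Let $\mathcal T_p$ be the vertex set of the $(p+1)$-regular tree and $\mathcal T=\prod_S\mathcal T_p$. Let $T_p$ be the sum over neighbours in the $p$-coordinate. For $c\in\mathcal T$, let $B_r(c)$ be the product of the balls of radius $r$ about the $c_p$. The \emph{box} $B(c)=B_1(c)$ is a product of stars. Put
$$\beta=|B(c)|=\prod_S(p+2),\qquad \theta=\prod_S\frac{p+1}{p+2},\qquad \sigma=\sum_S\frac{\log(2p+1)}{p+2}.$$

Let $X$ be a set of $n$ elements which is a disjoint union of quotients of $\mathcal T$ by subgroups of $\prod\mathrm{Aut}(\mathcal T_p)$. We fix a lift $\tilde x$ of each $x\in X$, and pull back functions on $X$ without comment. We call $x$ \emph{$r$-regular} if $B_r(\tilde x)$ injects into $X$.

Let $\T$ be the quotient of a normed real vector space of dimension at most $d$ by a lattice, and assume that $\T$ has diameter at most $d$. Let $a_p$ ($p\in S$) be endomorphisms of $\T$ with Lipschitz constant at most $p+1$. An \emph{eigenfunction} is a map $u:X\to\T$ with $T_pu=a_pu$ for all $p\in S$. Implied constants in this section depend only on $d$.

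\begin{prop}\label{main}
Let $Y\geq16$, $\ell=\log\log Y$ and $\epsilon=(\log Y)^{-4d}$. Suppose that the primes of $S$ are at most $Y$, that $\theta\le \ell/\log Y$, and that all but $n/\log Y$ points of $X$ are $3$-regular. If $\mathcal U$ is a set of eigenfunctions at mutual sup distance greater than $\epsilon$, then
$$\log|\mathcal U|\ll \frac{n\,\ell^4}{\sqrt{\log Y}} .$$
\end{prop}

We may assume $Y$ large. Note that $\sigma\ll\log Y$. For $0<\delta<1$, the Voronoi cells of a maximal $\delta/2$-separated set partition $\T$ into \emph{$\delta$-cells} of diameter at most $\delta$. A set of diameter $r$ meets $O((1+r/\delta)^d)$ of them. From now on $\delta=\epsilon e^{-4\sigma}$, so that $\log(1/\delta)\ll\log Y$. We write $u[F]$ for the list of $\delta$-cells containing the values of $u$ on a set $F$.

\subsection{Labels.}
Consider a star in $\mathcal T_p$, with centre $c$ and leaves $l_j$, $j\in\Z/(p+1)$. There are $p+3$ \emph{labels}: the residues $j$ and two symbols $\ast,\circ$. Let $F_\ast$ be the whole star, $F_\circ$ the set of leaves, and $F_j$ the star with $l_j$ removed.

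\begin{lem}\label{labels}
There are disjoint sets $G_i$ of vertices within distance $2$ of $c$, one for each label $i$, such that the stars centred on $G_i$ cover $F_i$.
\end{lem}

\begin{proof}
Each leaf has $p$ neighbours other than $c$, which we call its children. Let $G_\ast=\{c\}$. Let $G_\circ$ consist of one child of every leaf. Let $G_j$ consist of $l_{j+1}$ and one child of every leaf other than $l_j,l_{j+1}$. Each leaf must supply $1+(p-1)=p$ children, so these can be chosen distinct.
\end{proof}

\subsection{}\label{good}
A label for the box $B(c)$ is a tuple $i=(i_p)$. Put $F_i=\prod F_{i_p}$ and $G_i=\prod G_{i_p}$. The sets $G_i\subset B_2(c)$ are disjoint, and the boxes centred on $G_i$ cover $F_i$.

Call $v\in B(c)$ \emph{accessible} for $i$ if there is no $p$ with $i_p=\circ$ and $v_p=c_p$. Let $w_i(v)$ be the product of $2p+1$ over those $p$ for which $v_p$ is the leaf removed by $i_p$. The Hecke relation expresses the value at a leaf as $a_p$ times the value at the centre, minus the values at the $p$ other leaves. Applying it in each such coordinate gives, for eigenfunctions $u,u'$ and accessible $v$,
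\begin{equation}\label{lip}
\dist(u(v),u'(v))\le w_i(v)\max_{y\in F_i}\dist(u(y),u'(y)).
\end{equation}
Call $v$ \emph{good} for $i$ if it is accessible and $\log w_i(v)\le4\sigma$. Then $u[F_i]$ determines $u(v)$ to within $\epsilon$.

Choose $v$ and $i$ uniformly and independently. The probability that $v$ is inaccessible is at most $\sum_p\frac1{(p+2)(p+3)}\le\frac14$. The mean of $\log w_i(v)$ is at most $\sigma$. So by Markov's inequality \emph{$v$ is good for $i$ with probability at least $1/2$.}

\begin{lem}\label{boxent}
As $u$ runs over the eigenfunctions, $u[B(c)]$ takes at most $\exp(O(\beta\ell^2))$ values.
\end{lem}

\begin{proof}
Take $i_p=0$ for all $p$. Then every $v$ is accessible and $|F_i|=\theta\beta$. Put $\Lambda=Y^\ell$. First specify the $\delta/\Lambda$-cells of the values on $F_i$. The logarithm of the number of choices is
$$\ll\theta\beta\,\ell\log Y\le\beta\ell^2.$$
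By \eqref{lip} there then remain $O((1+w_i(v)/\Lambda)^d)$ choices for the $\delta$-cell at $v$.

Put $\alpha=1/\log Y$. Then $\log(1+x)\le x^\alpha/\alpha$ for $x\geq0$, and $\alpha\Lambda^\alpha=1$. So the mean over $v$ of $\log(1+w_i(v)/\Lambda)$ is at most the mean of $w_i(v)^\alpha$, which is
$$\prod_S\Big(1+\frac{(2p+1)^\alpha-1}{p+2}\Big)\le e^{O(\alpha\sigma)}\ll1. \qedhere$$
\end{proof}

We write $H$ for Shannon entropy.

\begin{lem}\label{area}
Let $(Z_y)_{y\in\mathcal Y}$ be finitely many random variables, each with finitely many values. Let $R\subset\mathcal Y$ contain each $y$ independently with probability $\pi$. Then
$$\sum_y\EE_R\, H(Z_y\mid Z_R)\le H(Z_{\mathcal Y})/\pi .$$
\end{lem}

\begin{proof}
By the chain rule, $H(Z_{\mathcal Y})\geq H(Z_R)\geq\sum_{y\in R}H(Z_y\mid Z_{R\setminus y})$. The event $y\in R$ is independent of $R\setminus y$. So the last sum has mean $\pi\sum_y\EE_R H(Z_y\mid Z_{R\setminus y})$. Further conditioning only lowers entropy.
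\end{proof}

\subsection{Proof of Proposition \ref{main}.}
Let $u$ be uniform in the finite set $\mathcal U$, and put $t=(\log Y)^{-1/2}$. Make the following choices independently of each other and of $u$. Put each point of $X$ in a set $R$ with probability $t/\beta$, and in a set $R'$ with probability $2\ell/\beta$. (This is at most $1$, since $\beta\geq 1/\theta$.) Give each $c\in X$ a uniform label $i(c)$ for the box $B(\tilde c)$. Now record:
\begin{itemize}
\item[(a)] $u[B(\tilde y)]$ for every $y\in R$;
\item[(b)] $u[F_{i(c)}]$ for every $2$-regular $c\in R'$;
\item[(c)] the $\epsilon$-cell of $u(x)$, for every $x$ which is not the image of a good point of one of the labelled boxes in (b).
\end{itemize}
The record determines each $u(x)$ to within $\epsilon$, and so determines $u$. Thus $\log|\mathcal U|$ is at most the entropy of the record, whatever the choices. We bound its mean over the choices.

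By Lemma \ref{boxent}, the mean entropy of (a) is $O(tn\ell^2)$.

For (b), fix a $2$-regular $c$. For $y\in B_2(\tilde c)$ put $Z_y=u[B(y)\cap B(\tilde c)]$. These $y$ have distinct images in $X$, and (a) determines $Z_y$ whenever the image of $y$ lies in $R$. The joint entropy of all the $Z_y$ is $O(\beta\ell^2)$. The variables $Z_y$ with $y\in G_i$ determine $u[F_i]$, and the $G_i$ are disjoint. Lemma \ref{area} therefore gives
$$\sum_i\EE_R\, H\big(u[F_i]\ \big|\ \mathrm{(a)}\big)\ll \frac{\beta}{t}\cdot\beta\ell^2 .$$
The number of labels is $\prod(p+3)\gg\beta/\theta$. So for a uniform label the mean conditional entropy is $O(\theta\beta\ell^2/t)$. Summing over $R'$, the mean entropy of (b) given (a) is $O(n\theta\ell^3/t)$.

For (c), let $x$ be $3$-regular. The $\beta$ points of $B(\tilde x)$ have distinct images $c$, all $2$-regular, and $x$ is the image of a point of each $B(\tilde c)$. The probability that this point is good for a uniform label depends only on the set of coordinates in which it is the centre. As $c$ varies, that set has the same distribution as in \S\ref{good}. So these $\beta$ probabilities have sum at least $\beta/2$, and $x$ occurs in (c) with probability at most $e^{-\ell}=1/\log Y$. The mean entropy of (c) is thus $O(n\ell/\log Y)$.

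Altogether
$$\log|\mathcal U|\ll n\Big(t\ell^2+\frac{\theta\ell^3}{t}+\frac{\ell}{\log Y}\Big)\ll\frac{n\ell^4}{\sqrt{\log Y}}. \qed$$

\section{Definite quaternion algebras}\label{s:def}

We prove Theorem \ref{def}. Implied constants depend only on $d$, and we may assume $N$ large. Put $n=|X|$ and $\mathcal L=\log\log N$, and let $\omega$ be the number of prime factors of $N$. For $x\in X$, let $O_x$ be its left order and $e_x=|O_x^\times/\pm1|$, a divisor of $12$. Eichler's mass formula \cite[Ch.~25]{Vo} gives
$$N/\mathcal L\ll n\ll N\prod_{q\mid N}(1+1/q)\ll N\log(2+\omega).$$
For any finite set $S$ of primes not dividing $N$, the set $X$ is a union of quotients of $\mathcal T$ by groups $O_x[1/S]^\times$, as in \S\ref{notation}.

\begin{lem}\label{loops}
All $x\in X$ outside an exceptional set of size $O(N^{1/2})$ have the following properties.
\begin{enumerate}
\item For every $S$, the vertices $v$ with $\prod p^{\dist(v_p,\tilde x_p)}\le N^{1/20}$ have distinct images in $X$.
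\item If $Q\,\|\,N$ and $1<Q\le N^{1/10}$, then $\prod_{q\mid Q}W_q$ does not fix $x$.
\end{enumerate}
\end{lem}

\begin{proof}
If (1) fails, some nonscalar $\gamma\in O_x[1/S]^\times$ has $\prod p^{\dist(\tilde x_p,\gamma\tilde x_p)}\le N^{1/10}$. A scalar multiple of $\gamma$ lies in $O_x$ and has this product as its reduced norm. If (2) fails, $O_x$ contains a nonscalar element of reduced norm $Q$. In both cases a quadratic order of discriminant $\Delta$, with $|\Delta|\le 4N^{1/10}$, embeds optimally in $O_x$.

For a given $\Delta$, the number of such $x$ is at most $h(\Delta)\prod_{q\mid N}m_q$, where the $m_q$ are the local embedding numbers \cite[Ch.~30]{Vo}. Here $m_q\le2$ for $q\mid N^-$. For $q^e\,\|\,N^+$, $m_q$ is at most twice the number of roots modulo $q^e$ of a monic quadratic of discriminant $\Delta$, so $m_q\le4q^{v_q(\Delta)/2}$. Since $h(\Delta)\ll|\Delta|$, the total is $O(4^\omega N^{1/4})$.
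\end{proof}

\subsection{}\label{setup}
Let $A=\{u\in(\R/\Z)^X:Iu=0\}$. This compact group is dual to $H_\lambda$. Its identity component is $V/L_\lambda$, where now $V=L_\lambda\otimes\R$. So its Riemannian volume is
$$\vol(A)=\vol(L_\lambda)\cdot|(H_\lambda)_{\tors}|.$$
Let $\mu$ be its Haar probability measure, and $A(r)$ the set of $u\in A$ of sup norm at most $r$. We will bound $\mu(A(r))$ from below for smaller and smaller $r$.

Let $P_p$ be the minimal polynomial of $\lambda(T_p)$. For $Q\le N$, let $V_Q\subset\R^X$ be the common kernel of the $P_p(T_p)$ with $p\le Q$, $p\nmid N$. Put $r(Q)=(4Q)^{-d}$. The operator $P_p(T_p)\in I$ has norm at most $(2p+2)^d$ for the sup norm. Hence the small real lift of an element of $A(r(Q))$ lies in $V_Q$. For $r<r(Q)$, a maximal $r$-separated subset of $A(r(Q))$ thus has at most $(3/r)^{\dim V_Q}$ elements, and
\begin{equation}\label{refine}
\mu(A(r(Q)))\le(3/r)^{\dim V_Q}\,\mu(A(r)).
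\end{equation}
Put $Q_0=(\omega+\mathcal L)^3$.

\begin{lem}\label{ampl}
If $Q_0\le Q\le N^{1/(40d)}$, then $\dim V_Q\ll nQ^{-1/2}+N^{1/2}$.
\end{lem}

\begin{proof}
Let $K_p$ be the kernel of $P_p(T_p)^2$ on $\mathcal T_p$, and $\mu_p$ the spectral measure of the tree. Then
$$K_p(o,o)=\int P_p^2\,d\mu_p,\qquad \sum_vK_p(o,v)^2=\int P_p^4\,d\mu_p.$$
Rescaled to $[-2,2]$, the measure $\mu_p$ lies between $2/3$ and $6$ times the semicircle law. All norms on polynomials of degree at most $d$ are equivalent, so $\sum_vK_p(o,v)^2\ll K_p(o,o)^2$.

For $u\in V_Q$, solve $P_p(T_p)^2u(\tilde x)=0$ for $u(\tilde x)$, and average over the primes $p\le Q$ not dividing $N$. There are at least $Q^{1/2}$ of them, and they involve disjoint sets of vertices $v\neq\tilde x$. We get $u(\tilde x)=\sum_vc(v)u(v)$ with $\sum c(v)^2\ll Q^{-1/2}$. If $x$ is not exceptional, the vertices involved have distinct images in $X$.

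Form the matrix whose $x$th row is $c$ for such $x$, and the $x$th unit vector otherwise. It acts as the identity on $V_Q$. So $\dim V_Q$ is at most the square of its Hilbert--Schmidt norm.
\end{proof}

\begin{lem}\label{coarse}
$-\log\mu(A(r(Q_0)))\ll N\mathcal L^{-1/3}$.
\end{lem}

\begin{proof}
It suffices to bound $\log|\mathcal U|$ for every $\mathcal U\subset A$ whose points are at mutual distance greater than $r(Q_0)$.

Suppose first that $\omega\geq20\log\mathcal L$. The $\lfloor\omega/10\rfloor$ smallest prime powers exactly dividing $N$ have product at most $N^{1/10}$. By Lemma \ref{loops}, the group generated by the corresponding $W_q$ has $O(2^{-\omega/10}n+N^{1/2})$ orbits on $X$. An element of $A$ is constant up to known signs on each orbit. So
$$\log|\mathcal U|\ll(2^{-\omega/10}n+N^{1/2})\log Q_0\ll N\mathcal L^{-1/3}.$$

Now suppose that $\omega<20\log\mathcal L$. Take $Y=\frac1{100}\log N$, and let $S$ be the set of primes $p\le Y$ not dividing $N$. By Mertens' theorem $\theta\ll\log(2+\omega)/\log Y$, so $\theta\le\log\log Y/\log Y$. Also $\prod_Sp^3\le4^{3Y}\le N^{1/20}$, so all nonexceptional points are $3$-regular.

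The ring $\mathcal O=\TT/I$ is an order in a totally real field of degree $e\le d$. Give $\mathcal O\otimes\R$ the norm $|\tau|^2=e^{-1}\mathrm{Tr}(\tau^2)$, and give $\T=\Hom(\mathcal O,\R/\Z)$ the metric coming from the dual norm. Nonzero elements of $\mathcal O$ have length at least $1$. The covering radius of a lattice of rank $e$, times the minimum of its dual, is at most $e/2$ \cite{Ba}. So $\T$ has diameter at most $d$. Multiplication by $\lambda(T_p)$ induces an endomorphism $a_p$ of $\T$ with Lipschitz constant at most $p+1$.

To $u\in A$ attach the function $x\mapsto(\tau\mapsto(\tau u)(x))$ from $X$ to $\T$. It is an eigenfunction. Since $|1|=1$, this construction does not decrease distances. Finally $r(Q_0)\geq(\log Y)^{-4d}$. Proposition \ref{main} gives
$$\log|\mathcal U|\ll n(\log\mathcal L)^4\mathcal L^{-1/2}\ll N\mathcal L^{-1/3}. \qedhere$$
\end{proof}

\subsection{End of the proof of Theorem \ref{def}.}
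We claim that $V$ is the common kernel of elements of $I$ of norm $N^{O(1)}$. The ring $\TT$ acts diagonalizably on $\R^X$. Suppose that a character $\lambda'$ occurring there has $\lambda'(W_q)=\lambda(W_q)$ for all $q$, but is not conjugate to $\lambda$. It differs from each of the at most $d$ conjugates at some $T_p$. A product of at most $d$ nonzero linear forms does not vanish identically on a grid with sides $\{0,\dots,d\}$. So some combination $T$ of these $T_p$, with coefficients in $\{0,\dots,d\}$, separates $\lambda'$ from all the conjugates. The minimal polynomial of $\lambda(T)$, evaluated at $T$, lies in $I$ and is not killed by $\lambda'$. Together with the $W_q-\lambda(W_q)$, these elements prove the claim.

Consequently, for $r_\ast=N^{-C}$ with $C=C(d)$ large, the small lifts of the elements of $A(r_\ast)$ lie in $V$. Hence $\vol(A(r_\ast))\le(2\sqrt n)^{\dim V}$.

Put $Q_{j+1}=Q_j^2$, and let $Q_J$ be the last term not exceeding $N^{1/(40d)}$. Apply \eqref{refine} to pass from $r(Q_j)$ to $r(Q_{j+1})$ for $j<J$, and then from $r(Q_J)$ to $r_\ast$. Since $\log N\ll\log Q_J$ and $V\subset V_{Q_J}$, Lemmas \ref{ampl} and \ref{coarse} give
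\begin{align*}
\log\vol(A)&=\log\vol(A(r_\ast))-\log\mu(A(r_\ast))\\
&\ll N\mathcal L^{-1/3}+\sum_{j\le J}\big(nQ_j^{-1/2}+N^{1/2}\big)\log Q_j\\
&\ll N\mathcal L^{-1/3}+\frac{n}{\omega+\mathcal L}\ \ll\ N\mathcal L^{-1/3}. \qed
\end{align*}

\section{Modular degrees and heights}\label{s:ht}

We prove Corollary \ref{height}. Write $A=A_f$ and $m=m_f$. Choose a prime $q\,\|\,N$ and take $N^-=q$. Let $\Phi$ be the geometric component group of the N\'eron model of $A$ at $q$, where $A$ has purely toric reduction. Implied constants again depend only on $d$.

\subsection{}
By the Eichler--Jacquet--Langlands correspondence, $f$ determines a line in $\R^X$, and so a system of eigenvalues $\lambda$ of degree $d$. A system occurring in $\R^X$ is determined by its values at the $T_p$ with $p\le N^4$: apply Sturm's bound to the forms of level $N^3$ obtained by deleting the Fourier coefficients of index not prime to $N$. So by multiplicity one, $L_\lambda$ has rank $d$ and spans the sum of the lines attached to the conjugates of $f$.

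The character group of the toric part of $J_0(N)$ at $q$ is the degree zero part of $\Z[X]$, with monodromy pairing $\langle x,y\rangle=e_x\delta_{xy}$ \cite[\S3]{Ri}. Let $L$ be its saturated $f$-isotypic sublattice. The pairing embeds $L$ in $L_\lambda$, with image containing $12L_\lambda$. So $\mathrm{disc}(L)\ll\vol(L_\lambda)^2$.

Conrad and Stein \cite[Theorem 6.1]{CS} prove that $m/|\Phi|=m_L/|\Phi_L|$. Here $\Phi_L$ is the cokernel of the map from the character group to $\Hom(L,\Z)$, and $m_L$ is the index of the image of $L$ in the image of that map. Thus $m_L|\Phi_L|=\mathrm{disc}(L)$, and
\begin{equation}\label{h1}
\log m\le 2\log\vol(L_\lambda)+\log|\Phi|+O(1).
\end{equation}

\subsection{}
The principal polarization of $J_0(N)$ induces a flat metric on the quotient $A(\C)$, of volume $1/m$. Let $G$ be the Gram determinant, for the Petersson product, of the pull-backs of a basis of N\'eron differentials of $A$. Then $h(A)=\frac12\log m-\frac12\log G+O(1)$.

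These pull-backs have integral Fourier expansions \cite{ARS}. If $g=\sum_\iota c_\iota f^\iota$ is a nonzero form with integral expansion, then one of its first $N^2$ coefficients is a nonzero integer. The corresponding coefficients of the conjugates $f^\iota$ are $O(N^2)$, so $\max|c_\iota|\gg N^{-2}$. The $f^\iota$ are orthogonal, and have norm $\gg1$ because their first coefficient is $1$. Hence $\|g\|\gg N^{-2}$, and Minkowski's theorem gives $G\geq N^{-O(1)}$. Therefore
\begin{equation}\label{h2}
h(A)\le\tfrac12\log m+O(\log N).
\end{equation}

\subsection{}
Let $\mathcal A$ be a principally polarized semistable abelian variety of dimension $g$ over a number field $k$. The formula of de Jong and Shokrieh \cite{dJS} implies that its stable height is at least
$$-O(g)+[k:\Q]^{-1}\sum_{v\nmid\infty}I_v\log \mathrm Nv.$$
Here $I_v$ is the mean of the squared norm over the Voronoi cell of the character lattice at $v$, with its monodromy pairing. If the reduction at $v$ is purely toric with component group $\Phi_v$, the cell has volume $|\Phi_v|^{1/2}$. Comparison with a ball then gives $I_v\gg_g|\Phi_v|^{1/g}$.

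Apply this to $\mathcal A=(A\times A^\vee)^4$, polarized by Zarhin's trick, over $k=\Q(A[15])$. The degree of $k$ is $O(1)$. At $v\mid q$ we have $|\Phi_v|\geq|\Phi|^4$, and the stable height of $\mathcal A$ is at most $8h(A)$. With \eqref{h2} this gives
$$\log|\Phi|\ll\log(\log m+\log N).$$
Inserting this in \eqref{h1}, we get $\log m\ll\log\vol(L_\lambda)+\log\log N$. Theorem \ref{def} and \eqref{h2} complete the proof. \qed

\section{Questions}\label{s:q}

\subsection{A fixed trace field.}
In \S\ref{s:ent} a prime $p$ saves a proportion about $1/p$, and these savings have divergent sum. In \S\ref{s:hyp} a relation at $\mathfrak q$ is used only when the boxes at the two ends of an edge share their $\mathfrak q$-coordinate. This loses a second factor of the degree of the Hecke operator, and over a fixed field the resulting series converges.

\medskip\noindent
\emph{Question. Is there an analogue of Proposition \ref{main} for $1$-cocycles on the congruence covers of a fixed $3$-manifold?}

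\subsection{A power saving.}
Our boxes must embed in $X$, which confines us to primes of size $O(\log N)$. The expected size of $\vol(L_\lambda)$ is far smaller than our bound: for a rational newform, the Frey--Szpiro conjecture predicts that it is polynomial in $N$.

\medskip\noindent
\emph{Question. Can Hecke operators of degree a power of $N$ be used to prove $\log\vol(L_\lambda)\ll_d N^{1-c}$ for some $c>0$ and every $d$?}

\end{document}
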